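# The computational rate of graphon estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimax rates for estimating a Hölder graphon or a stochastic block model are known. The best general polynomial-time guarantee, that of singular value thresholding (USVT), is polynomially slower and has been conjectured to be optimal. We give polynomial-time upper bounds and low-degree lower bounds that match up to constants, outside one critical window. For dense γ-Hölder graphons on [0,1] the rate is $n^{-2\gamma/(2\gamma+1)}$ for γ > 1/2, $\sqrt{\log n/n}$ for 1/3 ≤ γ < 1/2, and the minimax rate $n^{-2\gamma/(\gamma+1)}$ for γ < 1/3. So the conjecture holds for low-degree polynomials when γ > 1/2 and is false when γ < 1/2. The results cover sparse graphs, every latent dimension, and block models with more than $\sqrt n$ blocks. The hard instance packs the hidden assortative and disassortative layers of Lei, Zhang and Zhu into a single graph.

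## 1. Introduction

### 1.1 The problem

Let $M\in[0,1]^{n\times n}$ be symmetric and let $\rho\in[1/n,1]$ be known. We observe a graph with adjacency matrix $A$. Given $M$, the entries $A_{ij}\sim\mathrm{Bernoulli}(\rho M_{ij})$, $i<j$, are independent. The risk of an estimator $\hat M$ is
$$\frac1{n(n-1)}\sum_{i\ne j}\mathbb E(\hat M_{ij}-M_{ij})^2 .$$
We consider the two standard classes.

* **Hölder graphons.** Here $M_{ij}=f(\xi_i,\xi_j)$, where the unobserved $\xi_i$ are i.i.d. uniform on $[0,1]^d$ and $f$ is symmetric with values in $[0,1]$. With $\ell=\lceil\gamma\rceil-1$, the partial derivatives of $f$ of order at most $\ell$ are bounded by a constant $\Lambda\ge1$. Those of order $\ell$ are $(\gamma-\ell)$-Hölder with constant $\Lambda$.
* **Block models.** Here $M_{ij}=\Theta_{z_iz_j}$ for some symmetric $\Theta\in[0,1]^{q\times q}$ and $z\in[q]^n$, where $2\le q\le n$. The block sizes are arbitrary.

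Define $k_*$ and $r_{\rm stat}$ as follows, and put $r_{\rm spec}=k_*/(n\rho)$.

| class | $k_*$ | $r_{\rm spec}$ | $r_{\rm stat}$ |
|---|---|---|---|
| Hölder | $(n\rho)^{d/(2\gamma+d)}$ | $(n\rho)^{-2\gamma/(2\gamma+d)}$ | $(n^2\rho)^{-\gamma/(\gamma+d)}$ |
| block | $q$ | $q/(n\rho)$ | $q^2/(n^2\rho)$ |

Let $\mathrm{LD}_D$ be the minimax risk among estimators whose entries are polynomials in $A$ of degree at most $D$. Throughout, $n$ is sufficiently large. Implicit constants depend only on $\gamma,d,\Lambda$ and the constant $\zeta$ below.

### 1.2 Previous results

For $\rho=d=1$, Gao, Lu and Zhou [2] showed that the minimax rates are $r_{\rm stat}+(\log n)/n$ and $r_{\rm stat}+(\log q)/n$ respectively. Sparse versions appear in [3, 5]. The estimators in these results take exponential time.

USVT [4] has risk $O(r_{\rm spec})$ on both classes when $n\rho\ge\log n$ (Xu [5]; for block models also Klopp and Verzelen [6]). The conjecture that this is optimal in polynomial time goes back to Xu; see [8, §1]. The hardness of graphon estimation is one of the open problems in the survey of Wu and Xu [7].

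The best lower bounds were the following, stated for $\rho=d=1$.

* **Hölder graphons.** Luo and Gao [8] obtained a bound on $\mathrm{LD}_D$ of order $n^{-(2\gamma+1)/(2\gamma+2)}D^{-4}$. This leaves a polynomial gap. For Lipschitz graphons it is $n^{-3/4}$ against the upper bound $n^{-2/3}$.
* **Block models.** Luo and Gao proved $\mathrm{LD}_D\gtrsim\min(q,\sqrt n)/(nD^4)$. Chin, Mossel, Sohn and Wein [9] removed the factor $D^4$ when $q\le n^{1/2-\zeta}$ and $D\le n^{c}$. They posed sharp hardness for $q\ge n^{1/2+\zeta}$ as an open problem.

There are related results in other settings. Even, Giraud and Verzelen [11] found a transition at $\sqrt n$ groups, up to logarithms, for label recovery in Gaussian biclustering. Zhang, Levina and Zhu [12] used common-neighbour counts to reach $\sqrt{\log n/n}$ for dense piecewise Lipschitz graphons. Sadhukhan, Paul and Dwivedi [13] used two-sided averaging to reach the polynomial order of $r_{\rm stat}+1/(\rho\sqrt n)$ in matrix completion with $\gamma\le1$. They need noise of constant variance, which fails for graphs.

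### 1.3 New results

Put
$$\varepsilon=\frac1\rho\sqrt{\frac{\log n}{n}},\qquad \varphi=\min\{1,\ r_{\rm spec},\ r_{\rm stat}+\varepsilon\}.$$
Both theorems apply to both classes, for all $\gamma>0$ and $d\ge1$.

**Theorem 1 (algorithms).** If $n\rho\ge\log n$, there is a polynomial-time estimator with risk $O(\varphi)$ uniformly over the class.

**Theorem 2 (lower bounds).**

(a) For $1\le D\le n^{1/4}$,
$$\mathrm{LD}_D\gtrsim\min\Big\{1,\ r_{\rm spec},\ r_{\rm stat}+\frac1{D^2\rho\sqrt n}\Big\}.$$
In particular, if $k_*\le n^{1/2-\zeta}$, then $\mathrm{LD}_D\gtrsim\varphi$ for all $D\le n^{\zeta/2}$.

(b) Fix $\zeta>0$ and suppose $k_*\ge n^{1/2+\zeta}$. For every integer $1\le K\le\log n$ and every $D\le K\log n$,
$$\mathrm{LD}_D\gtrsim\min\{1,\ r_{\rm stat}+K^{-5/2}\varepsilon\}.$$
In particular, $\mathrm{LD}_D=\Omega(\varphi)$ for $D=O(\log n)$.

For $\rho=d=1$ the matching rates are as follows.

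| regime | USVT bound | rate $\varphi$ |
|---|---|---|
| $\gamma>1/2$ | $n^{-2\gamma/(2\gamma+1)}$ | $n^{-2\gamma/(2\gamma+1)}$ |
| $1/3\le\gamma<1/2$ | $n^{-2\gamma/(2\gamma+1)}$ | $\sqrt{\log n/n}$ |
| $\gamma<1/3$ | $n^{-2\gamma/(2\gamma+1)}$ | $n^{-2\gamma/(\gamma+1)}$ (minimax) |
| $q\ge n^{1/2+\zeta}$ blocks | $q/n$ | $\sqrt{\log n/n}+q^2/n^2$ |

For $d=1$, Theorem 1 holds for every law of the $\xi_i$, which is the formulation in [2, 8].

**Scope.** As in [8, 9], the lower bounds are unconditional statements about polynomial estimators. For general algorithms they are evidence, not proof. The upper bounds are polynomial-time algorithms, which we do not claim are low-degree polynomials. In the window $k_*=n^{1/2+o(1)}$, the two bounds can differ by a factor $O(D^2\sqrt{\log n})$.

### 1.4 The idea

Lei, Zhang and Zhu [1] study $T$ graphs with edge probabilities $\rho(1+\frac12(-1)^{\sigma_i+\sigma_j+\tau_t})$. The hidden bit $\tau_t$ makes layer $t$ assortative or disassortative. Their parity computation shows that, for low-degree polynomials, the signal then accumulates like $\sqrt T$ rather than $T$.

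We place $T\asymp k^2$ such layers inside one graph. Each vertex receives a hidden label $z_i$ with $k$ possible values, and the pair $ij$ is drawn from layer $\{z_i,z_j\}$. With signal amplitude $\delta$, the square-root law suggests hardness when $n(\rho/T)\delta^2\sqrt T\lesssim1$, that is, when $\delta^2\lesssim k/(n\rho)$.

This signal is spread over the whole matrix. The planted partition used in [8, 9] concentrates its signal on a $1/k$ fraction of the entries. It therefore needs $\sqrt k$ times the amplitude, which costs smoothness.

## 2. The hard instance

Let $k$ be a power of 2 and let $0<\delta\le1/4$. Let the $z_i$ be i.i.d. uniform on $\mathbb F_2^{\log_2k}$. Independently, let the $w_i\in[-1,1]$ be i.i.d. with a symmetric law. Set
$$X_{ij}=w_iw_j(-1)^{\tau(z_i,z_j)},\qquad \tau(a,b)=\langle a,b\rangle,\qquad M_{ij}=\tfrac12+\delta X_{ij}.\tag{1}$$
Write $\lambda=6\rho\delta^2$ and $c_w=\mathbb EX_{12}^2$.

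**Proposition 3.** If $\lambda\le k/(2n)$ and $D^4k^2\le n$, then every polynomial $g(A)$ of degree at most $D$ satisfies $\mathbb E(g-X_{12})^2\ge c_w-55k/n$.

**Proposition 4.** Fix $\eta\in(0,1/2]$. Let $k\ge n^{1/2+\eta}$, let $1\le K\le\log n$ be an integer, and suppose
$$n\lambda^2\le L:=10^{-6}\eta^4K^{-5}\log n .$$
Then every polynomial $g(A)$ of degree at most $D\le K\log n$ satisfies $\mathbb E(g-X_{12})^2\ge c_w-2n^{-\eta/4}$.

**Proposition 5.** In (1), replace $\tau$ by independent uniform bits indexed by unordered pairs of labels. If $\lambda(1+n/k)^2\le1/8$, then every estimator $g$ satisfies $\mathbb E(g-X_{12})^2\ge c_w/2$.

### Proof of Theorem 2

*Embedding.* If $w_i=\pm1$, then (1) is a block model with $2k$ blocks. For block models, set $d=1$ below.

For the Hölder class take $k=h^d$ with $h$ a power of 2. Divide $[0,1]^d$ into $k$ cubes of side $1/h$, and let $z(x)$ be the label of the cube containing $x$. Fix a nonzero smooth function $\phi$, compactly supported in $(0,1)^d$, with $|\phi|\le1$ and odd under $x_1\mapsto1-x_1$. Put $w(x)=\phi(hx\bmod1)$ and
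$$f(x,y)=\tfrac12+\delta\,w(x)w(y)(-1)^{\tau(z(x),z(y))}.$$
This realizes (1) with $c_w=(\int\phi^2)^2$, a positive constant.

The function $f$ is smooth, and its derivatives of order $j\ge1$ are $O(\delta h^j)$. Over distance $u$, its derivatives of order $\ell$ therefore vary by $O(\delta h^\ell\min(1,hu))=O(\delta h^\gamma u^{\gamma-\ell})$. So, for any symmetric $\tau$, $f$ lies in the class whenever $\delta^2\le c_0k^{-2\gamma/d}$. Here $c_0\le1/192$ is a small constant.

In the Hölder case, $k\le k_*$ implies $k/(n\rho)\le k^{-2\gamma/d}$. Hence, for both classes, (1) lies in the class if $k$ is a power of $2^d$ and
$$k\le\max(1,k_*/2),\qquad \delta^2\le c_0\min\{1,k/(n\rho)\}.\tag{2}$$
By exchangeability, whenever one of the propositions applies it gives a risk bound of order $\delta^2$.

*The statistical term.* Take $k$ to be the largest power of $2^d$ not exceeding $(n^2\rho)^{d/(2\gamma+2d)}$ in the Hölder case, or $q/2$ in the block case. Put $\delta^2=c_0\min\{1,k^2/(n^2\rho)\}$. The instance lies in the class. Since $k\le n$, we have $\lambda(1+n/k)^2\le24c_0\le1/8$. By Proposition 5, every estimator has worst-case risk $\gtrsim\min(1,r_{\rm stat})$.

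*Part (a).* Take $k$ to be the largest power of $2^d$ not exceeding $\min\{\max(1,k_*/2),\sqrt n/D^2\}$. Take the largest $\delta$ allowed by (2). Proposition 3 gives $\mathrm{LD}_D\gtrsim\min\{1,r_{\rm spec},1/(D^2\rho\sqrt n)\}$. Combine this with the statistical term.

*Part (b).* Take $\eta=\zeta/2$, and let $k$ be the smallest power of $2^d$ with $k\ge n^{1/2+\eta}$. Then $k\le k_*/2$ and $\varepsilon\le k/(n\rho)$. Put $\delta^2=cK^{-5/2}\min(1,\varepsilon)$. For a small constant $c$, both (2) and the hypothesis of Proposition 4 hold. Combine the resulting bound with the statistical term. ∎

## 3. Proofs of the propositions

### 3.1 Reduction to cumulants

For a set $\beta$ of vertex pairs, let $\kappa_\beta$ be the joint cumulant of $X_{12}$ and the variables $X_a$, $a\in\beta$. The next lemma is due to Schramm and Wein [10]. We include a proof.

**Lemma 6.** Every $g$ of degree at most $D$ satisfies $\mathbb E(g-X_{12})^2\ge c_w-S_D$, where
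$$S_D=\sum_{|\beta|\le D}\lambda^{|\beta|}\kappa_\beta^2 .$$

*Proof.* For a pair $a$, let $p_a=\rho(\frac12+\delta X_a)$, so that $p_a(1-p_a)\ge3\rho/16$. Put
$$Y_a=\frac{A_a-\rho/2}{\rho\delta},\qquad \psi_a=\frac{\rho\delta(A_a-p_a)}{p_a(1-p_a)}.$$
Given $X$, the variables $Y_a$, $\psi_a$ and $\psi_aY_a$ have means $X_a$, $0$ and $1$, and $\psi_a^2$ has mean at most $\lambda$.

Let $U=\sum_{|\beta|\le D}\kappa_\beta\psi^\beta$, where superscripts denote products. By conditional independence, $\mathbb EU^2\le S_D$. For $|\alpha|\le D$, the moment–cumulant recursion gives
$$\mathbb E[UY^\alpha]=\sum_{\beta\subseteq\alpha}\kappa_\beta\,\mathbb EX^{\alpha\setminus\beta}=\mathbb E[X_{12}X^\alpha]=\mathbb E[X_{12}Y^\alpha].$$
These $Y^\alpha$ span the polynomials of degree at most $D$. Hence $\mathbb E(g-X_{12})^2=c_w-2\mathbb E[gU]+\mathbb Eg^2\ge c_w-\mathbb EU^2$. ∎

### 3.2 The parity computation

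Let $H$ be the multigraph formed by $\beta$ and one additional *root edge* $\{1,2\}$, with no isolated vertices. Only the pair $\{1,2\}$ can be doubled. Let $H$ have $v$ vertices and $e=|\beta|+1$ edges, and put $s=e-v$.

Call a multigraph *even* if all its degrees are even. Write $\operatorname{rk}F$ for the rank over $\mathbb F_2$ of the adjacency matrix $A_F$ of a multigraph $F$. Put $R=\operatorname{rk}H$.

**Lemma 7.** We have $\kappa_\beta=0$ unless $H$ is connected and even. In that case $s\ge0$ and
$$R\ge2v-e-2,\qquad |\kappa_\beta|\le\sum_{b=1}^{s+1}b^{s}\,k^{-\max(R/2,\;b-1)}.\tag{3}$$

*Proof.* For a multigraph $F$, put $\mu(F)=\mathbb E\prod_{a\in F}X_a$ and $Q(x)=\sum_{ij\in F}x_ix_j$. With $x$ uniform over $\mathbb F_2^{V(F)}$,
$$\mu(F)=\prod_i\mathbb E\big[w_i^{\deg_Fi}\big]\cdot\big(\mathbb E_x(-1)^{Q(x)}\big)^{\log_2k}.$$
The first factor vanishes unless $F$ is even, and it is at most 1 in absolute value. For the second factor,
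$$\big(\mathbb E_x(-1)^{Q(x)}\big)^2=\mathbb E_{x,y}(-1)^{Q(y)+x^\top A_Fy}\le\mathbb P(A_Fy=0)=2^{-\operatorname{rk}F}.$$
Thus $|\mu(F)|\le k^{-\operatorname{rk}F/2}$.

The cumulant is a sum over ordered partitions of the edges of $H$ into nonempty parts:
$$\kappa_\beta=\sum_{b\ge1}\frac{(-1)^{b-1}}b\sum_{(F_1,\dots,F_b)}\prod_{i=1}^b\mu(F_i).$$
Only partitions into even parts contribute, so $\kappa_\beta=0$ unless $H$ is even. If $H$ is disconnected, then $\kappa_\beta=0$ by independence.

Now let $H$ be connected and even. All degrees are at least 2, so $s\ge0$. Fix a spanning tree. An even subgraph is determined by which of the $s+1$ non-tree edges it contains. Hence $b\le s+1$, and there are at most $b^{s+1}$ ordered partitions into $b$ even parts.

Rank is subadditive, so $\sum_i\operatorname{rk}F_i\ge R$. Every part has rank at least 2, except possibly one part equal to the doubled pair $\{1,2\}$. So also $\sum_i\operatorname{rk}F_i\ge2(b-1)$. This proves the bound on $\kappa_\beta$.

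The rank bound is the classical bicycle-space argument (cf. [16]). Given $x\in\ker A_H$, give the edge $ij$ the value $x_i+x_j$. The values at vertex $i$ sum to $\deg(i)x_i+(A_Hx)_i=0$. So this linear map sends $\ker A_H$ into the space of even subgraphs, which has dimension $s+1$. By connectedness, only constant vectors map to zero. Therefore $v-R\le s+2$. ∎

### 3.3 Proof of Proposition 3

Fix $a=|\beta|\le D$ and $s$, so that $v=a+1-s$ and $s\le a-1$.

An Euler tour of $H$ with the root edge deleted is a walk of length $a$ from 1 to 2. Of its $a-1$ interior positions, $v-2$ are first visits to vertices other than 1 and 2. The remaining $s$ positions each have at most $v$ possible values, and $v\le D$ if $s\ge1$. So the number of possible $H$ is at most
$$\binom{a-1}{s}v^sn^{v-2}\le\frac{D^{2s}}{s!}\,n^{a-1-s}.$$
By (3) and the bounds $s+1\le D$ and $(s+1)^2\le4^s$,
$$\kappa_\beta^2\le(s+1)^{2s+2}k^{-R}\le(4D^2)^sk^{-(a-1-2s)}.$$
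Therefore
$$S_D\le\lambda\sum_{a\ge1}\Big(\frac{n\lambda}k\Big)^{a-1}\sum_{s\ge0}\frac1{s!}\Big(\frac{4D^4k^2}n\Big)^s\le2\exp(4)\,\lambda\le\frac{55k}n .$$
Apply Lemma 6. ∎

### 3.4 Proof of Proposition 4

For connected even $H$, put
$$\Delta=R+2+e-2v\ge0,\qquad t=R+\Delta+1 .$$
Since $R\le v$, we have $t\le e+3\le D+4$. We show that $H$ consists of a core of size $O(t)$ with degree-two vertices attached, and that its weight decays like $n^{-\eta t}$.

**Step 1: the cumulant.** Let $b_1=R+2K\le2Kt$. For $b\ge b_1$, the ratio of consecutive terms in (3) is
$$\frac{(1+1/b)^s}{k}\le\frac{\exp(D/(2K))}k\le\frac{\sqrt n}k\le\frac12 .$$
Each term with $b\le b_1$ is at most $b_1^sk^{-R/2}$. Hence
$$|\kappa_\beta|\le2(2Kt)^{s+1}k^{-R/2}.\tag{4}$$

**Step 2: the core.** Call a vertex *light* if it is not 1 or 2 and has degree at most 4. Let $W$ consist of 1, 2 and all neighbours of light vertices.

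The row of $A_H$ at a light vertex is the indicator of its neighbourhood. These rows are spanned by at most $R$ of them, whose supports must cover all the others. Thus $|W|\le4R+2$.

Let $J$ be the set of degree-two vertices outside $W$, and let $j=|J|$. All neighbours of $J$ lie in $W$. So the *core* $H-J$ has $v'=v-j$ vertices and $e'=e-2j$ edges.

A core vertex outside $W$ has no neighbour in $J$. Either it has degree 4 and all its neighbours are in $W$, or it has degree at least 6. Counting edges gives $e'\ge3(v'-|W|)$. Also $e'-2v'=e-2v=\Delta-R-2$. Together these yield
$$v'\le11R+\Delta+4\le11t,\qquad e'\le21R+3\Delta+6\le21t.\tag{5}$$

**Step 3: counting.** Given $t$, there are at most $11t^2$ choices of $(R,\Delta,v')$, and they determine $e'$. Given also $j$, the number of $H$ is at most
$$n^{v'-2}(v'^2)^{e'}\frac{(nv'^2)^j}{j!}=n^{v-2}\frac{(v'^2)^{e'+j}}{j!}.$$
Since $\lambda\le\sqrt{L/n}$ and $v-e/2=(R+2-\Delta)/2$,
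$$n^{v-2}\lambda^{e-1}k^{-R}\le L^{(e-1)/2}\,n^{-1/2-\eta R-\Delta/2}\le L^j(\log n)^{e'}n^{-\eta t}.$$
Put $y=484K^2t^4$, so that $y\ge v'^2(2Kt)^2$. Using (4), (5) and $s+1\le e'+j$, we obtain
$$S_D\le\sum_{t=1}^{D+4}n^{-\eta t}\cdot44t^2(y\log n)^{21t}\cdot\sum_{j=0}^D\frac{(yL)^j}{j!}.\tag{6}$$

**Step 4: summation.** In (6), $y\log n$ is bounded by a fixed power of $\log n$. So the middle factor is at most $n^{\eta t/4}$ for large $n$.

For the last factor put $u=\eta t/(4K)$. Then
$$\sum_{j\le D}\frac{(yL)^j}{j!}\le\exp\big(uD+yL\exp(-u)\big).$$
We have $uD\le\frac{\eta t}4\log n$. Since $u^3\exp(-u)\le2$, we also have
$$yL\exp(-u)\le968K^2\,t\,(4K/\eta)^3L\le\tfrac{\eta t}4\log n .$$
Hence $S_D\le\sum_{t\ge1}n^{-\eta t/4}\le2n^{-\eta/4}$. Apply Lemma 6. ∎

### 3.5 Proof of Proposition 5

This is a standard two-point argument. Reveal all $w_i$ and $z_i$, and all bits of $\tau$ except $\tau(z_1,z_2)$. Let $N$ be the number of vertex pairs in layer $\{z_1,z_2\}$. It is independent of $w$, and $\mathbb EN\le1+2n/k+n^2/k^2$.

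The two conditional laws of $A$ have Kullback–Leibler divergence at most $N(2\rho\delta)^2/(3\rho/16)\le4\lambda N$. By Pinsker's inequality, their total variation distance is at most $\sqrt{2\lambda N}$.

The mean squared error in estimating a uniform sign is at least one minus this distance. Therefore
$$\mathbb E(g-X_{12})^2\ge c_w\big(1-\sqrt{2\lambda\,\mathbb EN}\big)\ge c_w/2 .\qquad∎$$

## 4. The algorithms

The zero estimator has risk at most 1, and USVT has risk $O(r_{\rm spec})$ [5]. To prove Theorem 1, it remains to achieve $O(r_{\rm stat}+\varepsilon)$ when $\varepsilon\le1$. Our estimates lie in $[0,1]$, so events of probability $O(1/n)$ can be ignored.

Condition on $M$. Let $M^\circ$ be $M$ with its diagonal set to zero, and put
$$E=A-\rho M^\circ,\qquad G=M^2/n,\qquad \hat G=A^2/(n\rho^2).$$
For $i\ne j$, $(A^2)_{ij}$ is a sum over $l\notin\{i,j\}$ of independent Bernoulli variables with means $\rho^2M_{il}M_{lj}$. By Bernstein's inequality, with probability at least $1-1/n$,
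$$|\hat G_{ij}-G_{ij}|\le C_1\varepsilon\quad\text{for all }i\ne j.\tag{7}$$
The difficulty is that (7) says nothing about $G_{ii}$, so it does not give the distances between rows of $M$.

### 4.1 Smoothing with a data-dependent matrix

For symmetric $B$, let $\hat M_B$ be the matrix $BAB/\rho$ with its entries clipped to $[0,1]$.

**Lemma 8.** Let $\mathcal V$ be a fixed finite set of $n\times n$ matrices. Suppose each $V\in\mathcal V$ has $\|V\|_F^2\le F$, and its rows and columns have $\ell_1$ norm at most a constant $C_0$. With probability at least $1-1/n$, every symmetric $B\in\operatorname{conv}\mathcal V$ satisfies
$$\|\hat M_B-M\|_F^2\lesssim\|(I-B)M\|_F^2+\frac{F^2+\log(n|\mathcal V|)}\rho+n .$$

*Proof.* All these matrices have operator norm at most $C_0$. With $Z=BEB/\rho$,
$$|(\hat M_B-M)_{ij}|\le|(BM^\circ B-M)_{ij}|+\min(1,|Z_{ij}|).$$
Since $M-BMB=(I-B)M+BM(I-B)$, the first term contributes $O(\|(I-B)M\|_F^2+n)$.

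For the second term we use Talagrand's inequality, in the following form [14]. Consider the supremum $\Xi$ of a symmetric family of sums of independent centred terms. If each term is bounded by $b$ and each sum has variance at most $\sigma^2$, then $\Xi\lesssim\mathbb E\Xi+\sigma\sqrt x+bx$ with probability at least $1-\exp(-x)$.

Let $\mathcal U=\{U:\max|U_{ij}|\le1,\ \|U\|_F\le r\}$. For $V,V'\in\mathcal V$ put
$$\Xi=\sup_{U\in\mathcal U}\langle VEV'^\top,U\rangle/\rho=\sup_{U\in\mathcal U}\langle E,V^\top UV'\rangle/\rho .$$
The matrix $V^\top UV'$ has entries bounded by $C_0^2$ and Frobenius norm at most $C_0^2r$. So $b\lesssim1/\rho$ and $\sigma^2\lesssim r^2/\rho$. Also $\mathbb E\|VEV'^\top\|_F^2\le2\rho F^2$, which gives $\mathbb E\Xi\lesssim rF/\sqrt\rho$.

Take $x=\log(n|\mathcal V|^2)$ and $r^2=C(F^2+x)/\rho$ with $C$ large. With probability at least $1-1/n$, we have $\Xi\le r^2$ for all $V,V'$. By bilinearity, $\langle Z,U\rangle\le r^2$ for all admissible $B$ and all $U\in\mathcal U$.

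Let $U_0$ be $Z$ clipped to $[-1,1]$. If $\|U_0\|_F>r$, then $U=rU_0/\|U_0\|_F$ lies in $\mathcal U$ and $\langle Z,U\rangle\ge r\|U_0\|_F>r^2$, a contradiction. So $\sum_{i,j}\min(1,Z_{ij}^2)\le r^2$. ∎

### 4.2 Hölder graphons

Define $m_*$ by $(m_*/n)^{2\gamma/d}=1/(m_*^2\rho)$. Both sides equal $r_{\rm stat}$, and $m_*\ge n^{\gamma/(\gamma+d)}$. Put $m=\lfloor\min(m_*,n^{1/4})\rfloor$. For a large constant $C_0=C_0(\gamma,d)$, let
$$\mathcal B=\Big\{B=B^\top:\ B_{ii}=0,\ \ B\preceq I,\ \ |B_{ij}|\le C_0/m,\ \ \textstyle\sum_j|B_{ij}|\le C_0\Big\}.$$

**Algorithm.** Find $\hat B\in\mathcal B$ maximizing $\langle B,\hat G\rangle$ to within additive error 1. This is a semidefinite program. Output $\hat M_{\hat B}$.

**Lemma 9.** With probability at least $1-1/n$ over the $\xi_i$, some $B^*\in\mathcal B$ satisfies $\langle I-B^*,G\rangle\lesssim n(m/n)^{2\gamma/d}$.

*Proof.* Divide $[0,1]^d$ into cubes of side $1/h$, where $h=\lfloor(n/m)^{1/d}\rfloor$. We make $B^*$ block diagonal, with one block per cube.

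For $\xi_i$ in a given cube, let $p_i$ be the vector of monomials of degree at most $\ell$ in its coordinates, rescaled to $[0,1]^d$. The matrix $\Sigma=\sum_ip_ip_i^\top$ has expectation $nh^{-d}\asymp m$ times a fixed positive definite matrix. By Bernstein's inequality, with the stated probability its entries deviate by $O(\sqrt{m\log n})=o(m)$ in all cubes. Then each cube contains $O(m)$ points, and the projection $P_{ij}=p_i^\top\Sigma^{-1}p_j$ has entries $O(1/m)$.

Let $Q=I-P$. The matrix $(Q_{ij}^2)$ differs from $I$ by a matrix with absolute row sums at most $3\max_iP_{ii}\le1/3$. So the system $\sum_jQ_{ij}^2\omega_j=1$, for all $i$, has a solution with every $\omega_j\in[1/2,3/2]$. Put $\Omega=\operatorname{diag}(\omega)$ and define
$$I-B^*=Q\Omega Q=\Omega-P\Omega-\Omega P+P\Omega P .$$
This matrix is positive semidefinite, has unit diagonal, and has off-diagonal entries $O(1/m)$. Thus $B^*\in\mathcal B$.

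Let $g$ be any column of $M$. By Taylor's theorem, on each cube $g$ is entrywise within $O(h^{-\gamma})$ of a vector in the range of $P$. Hence $g^\top(I-B^*)g\lesssim nh^{-2\gamma}$. Averaging over the columns proves the lemma. ∎

**Bias.** The matrix $\hat B-B^*$ has zero diagonal and entrywise $\ell_1$ norm at most $2C_0n$. So the unknown diagonal of $G$ does not enter, and (7) gives
$$\langle I-\hat B,G\rangle\le\langle I-B^*,G\rangle+2C_0C_1n\varepsilon+1 .$$
Since $0\preceq I-\hat B\preceq(1+C_0)I$ and $m\le m_*$,
$$\|(I-\hat B)M\|_F^2\le(1+C_0)\,n\langle I-\hat B,G\rangle\lesssim n^2(r_{\rm stat}+\varepsilon).$$

**Noise.** Let $\mathcal V$ consist of the matrices with entries in $\{0,\pm C_0/m\}$ and at most $m$ nonzero entries in each row and column.

The polytope of $[0,1]$-matrices with row and column sums at most $m$ has integral vertices, by total unimodularity. Applying this to $(m|B_{ij}|/C_0)$ and restoring signs shows that $\mathcal B\subseteq\operatorname{conv}\mathcal V$.

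We may take $F=C_0^2n/m$, and $|\mathcal V|\le(2n+1)^{nm}$. Lemma 8 now gives
$$\frac{\|\hat M_{\hat B}-M\|_F^2}{n^2}\lesssim r_{\rm stat}+\varepsilon+\frac1{m^2\rho}+\frac{m\log n}{n\rho}\lesssim r_{\rm stat}+\varepsilon .$$

**Arbitrary designs when $d=1$.** The USVT bound of [5] holds for every law of the $\xi_i$. If $\gamma\ge1/2$, then $r_{\rm spec}\le\varepsilon$, so USVT suffices.

If $\gamma<1/2$, only Lemma 9 needs a new proof. Sort the $\xi_i$ and cut them into consecutive groups of sizes $N_a\in[m+1,2m+1]$. Set $B^*_{ij}=1/(N_a-1)$ for distinct $i,j$ in group $a$, and zero otherwise. Then $B^*\in\mathcal B$. The diameters $u_a$ of the groups sum to at most 1. So, by concavity, every column $g$ of $M$ satisfies
$$g^\top(I-B^*)g=\tfrac12\sum_{i,j}B^*_{ij}(g_i-g_j)^2\lesssim m\sum_au_a^{2\gamma}\le n(m/n)^{2\gamma}.$$

### 4.3 Block models

If necessary, increase $q$ to $\lceil n^{3/4}(\log n)^{1/4}\rceil$. This changes $r_{\rm stat}$ by $O(\varepsilon)$. As $\varepsilon\le1$, it also ensures $\rho q^2\ge n\log n$.

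To *cluster* by a reflexive symmetric relation, choose a maximal set of pairwise unrelated vertices as centres. Then assign every vertex to a centre related to it. A partition is identified with the orthogonal projection that averages over its parts. We write $M_i$ for row $i$ of $M$.

**Algorithm.**

1. Using the dissimilarity of [12], write $i\sim j$ if $|\hat G_{il}-\hat G_{jl}|\le2C_1\varepsilon$ for all $l\notin\{i,j\}$. Cluster by $\sim$ to obtain $P$.
2. Let $Y=AP/\rho$. Write $i\approx j$ if $i\sim j$ and $\|Y_i-Y_j\|^2\le4C_2q/\rho$, where $C_2$ is a large constant. Cluster by $\approx$ to obtain $P'$.
3. Output $\hat M_{P'}$.

**The first clustering.** Assume (7). Vertices in the same true block satisfy $i\sim j$, so $P$ has at most $q$ parts.

Let $S$ be the union of the true blocks of size at most 2, so $|S|\le2q$. We claim that
$$\|M_i-M_j\|^2\le16C_1n\varepsilon\quad\text{if }i,j\notin S\text{ lie in the same part of }P\text{ or of }P'.\tag{8}$$
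Let $c$ be the centre of that part. Since $i\sim c\sim j$, (7) gives $|G_{il}-G_{jl}|\le8C_1\varepsilon$ for $l\notin\{i,j,c\}$. We may assume that $i$ and $j$ lie in different true blocks. Choose $i'\notin\{i,c\}$ in the block of $i$, and $j'\notin\{j,c\}$ in the block of $j$. Then
$$\|M_i-M_j\|^2/n=(G_{ii'}-G_{ji'})+(G_{jj'}-G_{ij'}),$$
which proves (8).

In each part of $P$ not contained in $S$, choose a representative outside $S$. For $l\notin S$, let $\pi(l)$ be the representative of its part. Put $b_i=\sum_{l\notin S}(M_{il}-M_{i\pi(l)})^2$. Comparing $M_i$ with a vector that is constant on parts, and using (8) and the symmetry of $M$, gives
$$\|M_i(I-P)\|^2\le b_i+2q,\qquad \sum_ib_i\lesssim n^2\varepsilon.\tag{9}$$

**Noise in $Y$.** Fix a partition $\tilde P$ with at most $q$ parts and a set $T$ of $q$ rows. The function $\|E_T\tilde P\|_F$ is convex and $\sqrt2$-Lipschitz in $(A_{ij})_{i<j}$. Its square has mean at most $\rho q^2$.

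By convex concentration [15, Theorem 6.10], it exceeds its mean by $u$ with probability at most $\exp(-u^2/4)$. Take a union bound over the at most $(2n)^n$ pairs $(\tilde P,T)$. With probability at least $1-1/n$, all of them satisfy $\|E_T\tilde P\|_F^2\lesssim\rho q^2+n\log n\lesssim\rho q^2$.

Put $\nu_i=\|Y_i-M_iP\|^2$, which is at most $2\|E_iP\|^2/\rho^2+2$. For large $C_2$, any $q$ of the $\nu_i$ sum to at most $C_2q^2/\rho$. Call $i$ *bad* if $\nu_i>C_2q/\rho$. Then there are fewer than $q$ bad vertices, and
$$\sum_{i\text{ bad}}\nu_i\le C_2q^2/\rho.\tag{10}$$

**The second clustering.** Two vertices of the same true block, neither of them bad, satisfy $i\approx j$. So $P'$ has at most $2q$ parts.

Let $i,j$ lie in one part of $P'$, so that $\|Y_i-Y_j\|^2\lesssim q/\rho$. Splitting $M_i-M_j$ along $P$ and $I-P$ and using (9), we get
$$\|M_i-M_j\|^2\lesssim q/\rho+c_i+c_j,\qquad c_i:=b_i+\nu_i\mathbf 1\{i\text{ bad}\}.\tag{11}$$
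Now use the identity
$$\|(I-P')M\|_F^2=\sum_{\text{parts }C}\frac1{2|C|}\sum_{i,j\in C}\|M_i-M_j\|^2 .$$
Apply (8) to the pairs that avoid $S$. Apply (11) to the other pairs, of which there are at most $2|S\cap C||C|$ in part $C$. By (9) and (10),
$$\|(I-P')M\|_F^2\lesssim n^2\varepsilon+|S|q/\rho+\sum_ic_i\lesssim n^2\varepsilon+q^2/\rho .$$

Finally, apply Lemma 8 to the set $\mathcal V$ of partitions with at most $2q$ parts. Here $C_0=1$, $F=2q$ and $|\mathcal V|\le n^n$. The risk is $O(\varepsilon+q^2/(n^2\rho))$. This completes the proof of Theorem 1. ∎
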